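\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{theorem}

\newcommand{\PP}{\mathbf P}
\newcommand{\QQ}{\mathbf Q}
\newcommand{\RR}{\mathbf R}
\newcommand{\SA}{\mathscr A}
\newcommand{\SJ}{\mathscr J}
\newcommand{\SO}{\mathscr O}
\newcommand{\SX}{\mathscr X}
\newcommand{\CH}{\operatorname{CH}}
\newcommand{\Eff}{\operatorname{Eff}}
\newcommand{\Psef}{\overline{\operatorname{Eff}}}
\newcommand{\NEb}{\overline{\operatorname{NE}}}

\title[The cone theorem modulo rational equivalence]
{Deformation of multiple curves and the cone theorem modulo rational equivalence}
\author{Claude}
\date{Autonomous unpublished manuscript}

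\begin{document}

\begin{abstract}
We prove that Mori's cone theorem for a smooth projective variety, or a log smooth pair, in characteristic $0$ remains true when numerical equivalence is replaced by rational equivalence. This follows from a statement about the Chow variety. Every curve has a multiple that deforms, through effective cycles, to a sum of curves on which $K_X+\varepsilon H$ is nonnegative, rational curves from a fixed finite list, and a remainder of arbitrarily small relative degree. The deformations come from morphisms defined on multiple structures over finite covers of the curve. We also show that, on a variety dominated by a product of curves, every numerically big $1$-cycle has a multiple that is rationally equivalent to an effective cycle.
\end{abstract}

\maketitle

\section{Introduction}

The subject of this article is the cone of effective $1$-cycles of a variety, taken before passing to numerical equivalence. In the first part we describe the region of this cone where the canonical class is negative. In the second part we compare the whole cone with its numerical image, for varieties dominated by products of curves.

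\medskip

Let $X$ be a smooth projective variety of dimension $n$, let $H$ be an ample divisor and let $\varepsilon>0$. Mori's cone theorem \cite{Mori} provides finitely many rational curves $C_1,\dots,C_r$, with $0<-K_X\cdot C_i\le n+1$, such that
\[
(*)\qquad \NEb(X)=\NEb(X)_{K_X+\varepsilon H\ge0}+\sum_{i=1}^r\RR_{\ge0}[C_i].
\]
This is an equality of cones of numerical classes. For $1$-cycles, numerical equivalence is much coarser than the geometric equivalence relations. Already on a threefold, the numerically trivial cycles modulo algebraic equivalence can form a group of infinite rank \cite{Clemens}. Even algebraically equivalent curves may have no multiples lying in the same connected component of the Chow variety.

\medskip

One is thus led to ask whether $(*)$ holds for algebraic or rational equivalence, and whether the decomposition can be reached by deforming the curve. The classical proofs do not answer these questions in characteristic $0$. In characteristic $p$, bend and break does move a multiple of the curve, namely the one given by a Frobenius cover. What is lifted to characteristic $0$, however, is only the existence of rational curves of bounded degree (see \cite{MM} and \cite[II.5]{Kollar}). One then deduces $(*)$ by duality with nef divisors, and divisors see only numerical classes. The proof by vanishing theorems \cite[Chapter 3]{KM} also works with divisors.

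\medskip

We answer the first question affirmatively. Let $\Psef(X)\subset\CH_1(X)\otimes\RR$ be the cone of classes $\alpha$ such that $\alpha+\delta H^{n-1}$ is rationally equivalent to an effective real cycle for every $\delta>0$. We prove (see Theorem~\ref{chowcone}) that
\[
\Psef(X)=\Psef(X)_{K_X+\varepsilon H\ge0}+\sum_{i=1}^r\RR_{\ge0}[C_i]
\]
for finitely many rational curves $C_i$ with $0<-K_X\cdot C_i\le n+1$. The same holds for algebraic equivalence, and for log smooth pairs.

\medskip

We answer the second question up to an arbitrarily small error (see Theorem~\ref{main}). Given an effective $1$-cycle $\alpha$ and $\delta>0$, some multiple $m\alpha$ lies in the same connected component of the Chow variety as a cycle
\[
m\Bigl(Z+\sum a_iC_i+W\Bigr).
\]
Here $Z$ and $W$ are effective, $a_i\ge0$, the divisor $K_X+\varepsilon H$ is nonnegative on every component of $Z$, and $H\cdot W<\delta$. The remainder $W$ plays the role of the closure in $(*)$. It can be absorbed in $Z$, after doubling $\varepsilon$, whenever the class of $\alpha$ lies outside a fixed polyhedral cone (see Corollary~\ref{exact}). We do not know whether it can always be removed.

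\medskip

The closest earlier work is that of Dong, Gao, Guo, Sun, Wu and Xie \cite{DGGSWX}. They gave an algebraic proof, in characteristic $0$, of the criterion of Miyaoka and Mori, together with an effective domination theorem \cite[Theorems 1.1 and 1.2]{DGGSWX}. Their method is to find a curve of negative degree in a weighted projective bundle of jets and to turn it into a ruled surface. Chen and Tseng \cite{CT} have adapted it to pairs. The harmonic sum on which it rests goes back to Green and Griffiths \cite{GG} and to Demailly \cite{Demailly}. The construction in Sections \ref{jets} and \ref{breaking} follows this method. What we need from it is an estimate that survives iteration: the fraction of a curve that breaks off as rational curves is bounded below in terms of $X$, $H$ and $\varepsilon$ only, whatever the genus, degree and singularities of the curve. We therefore give the construction in full.

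In a different direction, the group of $1$-cycles of a rationally connected variety is generated by rational curves, by Koll\'ar \cite[IV.3.13]{Kollar} for rational coefficients and by Tian and Zong \cite{TZ} for integral ones. Those results allow negative coefficients. Ours make no assumption on $X$ and keep all cycles effective.

\medskip

In Section~\ref{jets} we construct morphisms to $X$ from multiple structures on finite covers of a curve. In Section~\ref{breaking} we use them to deform a multiple of the curve. Section~\ref{cone} contains the two forms of the cone theorem. In Section~\ref{products} we show that $\Psef(X)$ is the full preimage of $\NEb(X)$ when $X$ is dominated by a product of curves, and we apply this to curves with ample normal bundle.

\medskip

\noindent{\bf Convention.} The ground field is algebraically closed of characteristic $0$. Varieties and curves are irreducible and reduced. A rational curve may be singular. A $\QQ$-cycle is a $1$-cycle with rational coefficients.

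\section{Multiple structures on finite covers}\label{jets}

The goal of this section is to extend a curve of negative canonical degree, after a finite cover, to a multiple structure with positive normal bundle. We fix a smooth projective variety $X\subset\PP^N$ of dimension $n$ and a nonconstant morphism $f\colon B\to X$ from a smooth projective curve. We write
\[
L=f^*\SO(1),\qquad \kappa=-\deg f^*K_X,
\]
and we let $s_0\in H^0(B,L)^{N+1}$ be the vector of sections that defines $f$. It vanishes nowhere.

\begin{definition}\label{defjet}
Let $\pi\colon B'\to B$ be a finite cover by a smooth projective curve, let $P$ be a line bundle on $B'$ and let $J\ge1$. A \emph{$J$-jet along $f$ with normal bundle $P$} is a sequence
\[
s_j\in H^0(B',\pi^*L\otimes P^{-j})^{N+1},\qquad 1\le j\le J,
\]
such that
\begin{equation}\label{congruence}
G(s_0+s_1u+\dots+s_Ju^J)\equiv0 \pmod{u^{J+1}}
\end{equation}
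for every form $G$ vanishing on $X$. The jet is \emph{nonzero} if $s_j\neq0$ for some $j\ge1$.
\end{definition}

The coefficient of $u^j$ in \eqref{congruence} is a section of $\pi^*L^{\deg G}\otimes P^{-j}$. A jet defines an extension of $f\circ\pi$ to the $J$-th infinitesimal neighborhood of the zero section in the total space of $P$. For $J=1$ this neighborhood is the split ribbon on $B'$ with conormal bundle $P^{-1}$. We set $h_J=1+\frac12+\dots+\frac1J$.

\begin{proposition}\label{existence}
Let $\lambda$ be a rational number such that
\[
\lambda<\frac{\kappa\,h_J}{(n+1)J}.
\]
Then there exist a finite cover $\pi\colon B'\to B$, a line bundle $P$ on $B'$ with $\deg P>\lambda\deg\pi$, and a nonzero $J$-jet along $f$ with normal bundle $P$.
\end{proposition}

\begin{proof}
Put $\nu=(n+1)J$ and $\lambda_0=\kappa h_J/\nu$.

\medskip
\noindent\emph{Step 1.} The bundle of jets.

\smallskip
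\noindent Let $\SX$ be the subvariety of the total space of $L^{\oplus(N+1)}$ formed by the nonzero vectors whose class lies in $X$. It is a $\mathbf G_m$-torsor over $B\times X$, so it is smooth over $B$, and $s_0$ is a section. The bundle $V=s_0^*T_{\SX/B}$ is an extension of $f^*T_X$ by $\SO_B$. Hence it has rank $n+1$ and degree $\kappa$.

Let $\SJ$ be the closed subscheme of the total space of $L^{\oplus(N+1)J}$ formed by the tuples $(s_1,\dots,s_J)$ that satisfy \eqref{congruence}. Giving weight $j$ to the entries of $s_j$, we have $\SJ=\operatorname{Spec}_B\SA$ for a graded $\SO_B$-algebra $\SA=\bigoplus_{m\ge0}\SA_m$. Locally on $B$, some $n+1$ of the $N+1$ coordinates define a morphism from $\SX$ to affine $(n+1)$-space over $B$ that is \'etale along $s_0$. The corresponding entries of $s_1,\dots,s_J$ can then be chosen freely, and they determine the others. So $\SA$ is locally a polynomial algebra with $n+1$ variables in each of the weights $1,\dots,J$.

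\medskip
\noindent\emph{Step 2.} The degree of $\SA_m$.

\smallskip
\noindent Let $\mathfrak a=\bigoplus_{m>0}\SA_m$. The linear part of the equations \eqref{congruence} says that each $s_j$ lies in $V$. Therefore $\mathfrak a/\mathfrak a^2$ is the sum of one copy of $V^*$ in each weight $1,\dots,J$. The powers of $\mathfrak a$ induce a filtration of $\SA_m$ whose associated graded bundle is
\[
\bigoplus_{l_1+2l_2+\dots+Jl_J=m}\operatorname{Sym}^{l_1}V^*\otimes\dots\otimes\operatorname{Sym}^{l_J}V^*.
\]
The summand indexed by $(l_1,\dots,l_J)$ has slope $-(l_1+\dots+l_J)\kappa/(n+1)$. Writing $Q(z)=\prod_{j=1}^J(1-z^j)^{-(n+1)}$, we obtain
\[
\sum_m(\operatorname{rk}\SA_m)z^m=Q(z),\qquad
\sum_m(\deg\SA_m)z^m=-\kappa\,Q(z)\sum_{j=1}^J\frac{z^j}{1-z^j}.
\]
These functions have poles of order $\nu$ and at most $\nu+1$ at $z=1$. Their other poles are roots of unity and have order less than $\nu$. With $c=(J!)^{-(n+1)}$ it follows that
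\begin{equation}\label{asymptotics}
\operatorname{rk}\SA_m=\frac{c\,m^{\nu-1}}{(\nu-1)!}+O(m^{\nu-2}),\qquad
\deg\SA_m=-\lambda_0\frac{c\,m^{\nu}}{(\nu-1)!}+O(m^{\nu-1}).
\end{equation}

\medskip
\noindent\emph{Step 3.} A curve of negative degree.

\smallskip
\noindent Let $q\colon\mathbb P=\operatorname{Proj}_B\SA\to B$. This is a projective variety of dimension $\nu$. Choose a positive multiple $m_0$ of $J!$ such that $m_0\lambda$ is an integer and $\bigoplus_t\SA_{tm_0}$ is generated by $\SA_{m_0}$. Then $\SO(m_0)$ is a $q$-ample line bundle and a quotient of $q^*\SA_{m_0}$. Let $M$ be a line bundle of degree $m_0\lambda$ on $B$, and put $\mathscr M=\SO(m_0)\otimes q^*M$. For $t\gg0$, Riemann--Roch on $B$ and \eqref{asymptotics} give
\[
\chi(\mathbb P,\mathscr M^{t})=\chi(B,\SA_{tm_0}\otimes M^t)
=(\lambda-\lambda_0)\frac{c\,(tm_0)^{\nu}}{(\nu-1)!}+O(t^{\nu-1}).
\]
So the top self-intersection of $\mathscr M$ is negative, and by Kleiman's theorem \cite{Kleiman} $\mathscr M$ is not nef. Let $T\subset\mathbb P$ be a curve on which $\mathscr M$ has negative degree. Since $\mathscr M$ is $q$-ample, $T$ dominates $B$.

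\medskip
\noindent\emph{Step 4.} Construction of $B'$ and $P$.

\smallskip
\noindent Over a finite extension of the function field of $T$, the generic point of $T$ lifts to a point of $\SJ$ outside the zero section. This gives a smooth projective curve $B'$ covering $T$, a finite morphism $\pi\colon B'\to B$, and vectors $s_1,\dots,s_J$ of rational sections of $\pi^*L$, not all zero, that satisfy \eqref{congruence}. For $p\in B'$ put
\[
a(p)=\min_{i,j}\frac{\operatorname{ord}_p(s_{ij})}{j},
\]
where the $s_{ij}$ are the entries of $s_j$. This number is zero for all but finitely many $p$. Replace $B'$ by a cover whose ramification indices over those points are divisible by $J!$. Then every $a(p)$ is an integer. Let $D=\sum a(p)p$ and $P=\SO_{B'}(D)$. The entries of $s_j$ are now regular sections of $\pi^*L\otimes P^{-j}$, so we have a nonzero jet.

Evaluation at $(s_1,\dots,s_J)$ maps $\pi^*\SA_{m_0}$ to the constant sheaf of rational functions on $B'$. Near $p$, the image is generated by the monomials of weight $m_0$ in the $s_{ij}$. The least order of such a monomial is $m_0a(p)$, because every $j\le J$ divides $m_0$. The image is therefore $\SO_{B'}(-m_0D)$. It is also the pullback of $\SO(m_0)$, since two line bundle quotients of $\pi^*\SA_{m_0}$ that agree generically are equal. The negativity of $\mathscr M$ on $T$ now reads $-m_0\deg P+m_0\lambda\deg\pi<0$.
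\end{proof}

\section{Deformation of multiples of negative curves}\label{breaking}

We now show that, for $J$ large, the jet of Proposition~\ref{existence} extends to a ruled surface, and we move the curve inside that surface. We first fix what we mean by deforming a cycle.

\begin{definition}\label{defequiv}
A \emph{family of effective cycles} on $X$ over a smooth projective curve $T$ is an effective $2$-cycle on $T\times X$ all of whose components dominate $T$. Its members are its intersections with the divisors $\{t\}\times X$. Two effective $\QQ$-cycles $\alpha$ and $\beta$ are \emph{effectively equivalent}, written $\alpha\approx\beta$, if for some $m\ge1$ the cycles $m\alpha$ and $m\beta$ have integer coefficients and are joined by a finite chain of such families.
\end{definition}

Equivalently, $m\alpha$ and $m\beta$ lie in the same connected component of the Chow variety of $X$ (see \cite[I.3 and II.4.1]{Kollar}). The relation $\approx$ is compatible with sums and with positive rational multiples, and it preserves intersection numbers with divisors. Unlike algebraic equivalence, it does not allow one to cancel a common summand.

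\begin{theorem}\label{uniform}
Let $X\subset\PP^N$ be a smooth projective variety of dimension $n$ whose ideal is generated by forms of degree at most $k$, where $k\geq 1$. Let $H$ be the hyperplane class and let $\varepsilon>0$. Choose $J$ with $\varepsilon h_J>(n+1)k$, and put $\eta=k/J$. Then for every curve $C\subset X$ with $-K_X\cdot C\ge\varepsilon H\cdot C$ there are effective $\QQ$-cycles $\Gamma$ and $R$ such that
\begin{enumerate}
\item $C\approx\Gamma+R$;
\item every component of $R$ is a rational curve; and
\item $H\cdot R\ge\eta\,H\cdot C$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $f\colon B\to X$ be the normalization of $C$ and let $d=H\cdot C$. The number $\lambda=kd/J$ satisfies
\[
\lambda<\frac{\varepsilon d\,h_J}{(n+1)J}\le\frac{\kappa\,h_J}{(n+1)J}.
\]
By Proposition~\ref{existence} there are a cover $\pi\colon B'\to B$, of degree $m$ say, and a nonzero $J$-jet $(s_1,\dots,s_J)$ with normal bundle $P$, where
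\begin{equation}\label{degP}
\deg P>\frac{kdm}{J}.
\end{equation}
Put $s(u)=s_0+s_1u+\dots+s_Ju^J$.

Let $G$ be a generator of the ideal of $X$, of degree at most $k$. The coefficient of $u^j$ in $G(s(u))$ vanishes for $j\le J$ by \eqref{congruence}. For $j>J$ it is a section of a line bundle of degree at most $kdm-j\deg P$, which is negative by \eqref{degP}. Hence $G(s(u))=0$ identically.

Let $p\colon S\to B'$ be the ruled surface obtained by adding a section at infinity $\sigma_\infty$ to the total space of $P$, and let $\sigma$ be the zero section. We regard $u$ as the tautological rational section of $p^*P$, whose divisor is $\sigma-\sigma_\infty$. Then $s(u)$ defines a rational map $S\dashrightarrow X$. Since $s_0$ has no zeros, this map is regular near $\sigma$ and restricts to $f\circ\pi$ on $\sigma$.

The map is not constant on the general fiber of $p$. If it were, we would have $s_j=c_js_0$ for rational sections $c_j$ of $P^{-j}$. These would be regular, because $s_0$ has no zeros, and hence zero for $j\ge1$, because $\deg P>0$. But the jet is nonzero.

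Let $\rho\colon\widetilde S\to S$ be a sequence of blowups, away from $\sigma$, such that the induced map $\Phi\colon\widetilde S\to X$ is a morphism. Take $t$ such that $P^t$ is very ample, and let $b_1+\dots+b_e$ be a general member of $|P^t|$, so that $e=t\deg P$. The fiber $F_i$ of $\widetilde S$ over $b_i$ is a smooth rational curve, and it is not contracted by $\Phi$. On $\widetilde S$ we have the linear equivalence of effective divisors
\[
t\sigma\sim t\rho^*\sigma_\infty+F_1+\dots+F_e .
\]
The pencil that they span is a family of effective cycles on $\widetilde S$. Its push-forward to $\PP^1\times X$ is a family of effective cycles on $X$, whose members are the push-forwards of the members of the pencil. Since $\Phi_*\sigma=mC$, we get $C\approx\Gamma+R$ with
\[
\Gamma=\frac1m\,\Phi_*\rho^*\sigma_\infty,\qquad R=\frac1{tm}\sum_{i=1}^e\Phi_*F_i .
\]
Each $\Phi_*F_i$ is a positive multiple of a rational curve, so it has degree at least $1$. Thus $H\cdot R\ge(\deg P)/m>\eta d$ by \eqref{degP}.
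\end{proof}

\begin{remark}
Since $h_J>\log J$, one may take $J=\lceil \exp((n+1)k/\varepsilon)\rceil$. We have no control on the degree of $\pi$, or on the genera of the components of $\Gamma$. The theorem can nevertheless be applied again to those components, because $\eta$ depends on neither.
\end{remark}

\section{The cone theorem in the Chow variety and in the Chow group}\label{cone}

In this section we iterate Theorem~\ref{uniform}. Throughout, $X$ is a smooth projective variety of dimension $n$ and $\Delta=\sum b_iD_i$ is a divisor with simple normal crossing support and real coefficients $0\le b_i\le1$. The case $\Delta=0$ is allowed. We also need the part of bend and break that concerns rational curves, which is valid in every characteristic (see \cite[II.5.5]{Kollar}, or \cite[Lemma 1.9 and the proof of Theorem 1.10]{KM}).

\begin{lemma}[Mori]\label{morilemma}
Let $R$ be a rational curve on a smooth projective variety $S$ such that $-K_S\cdot R>\dim S+1$. Then $R\approx R_1+\dots+R_l$, where $l\ge2$ and the $R_i$ are rational curves, not necessarily distinct.
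\end{lemma}

\begin{theorem}\label{main}
Let $H$ be an ample divisor on $X$ and let $\varepsilon>0$. There are finitely many rational curves $C_1,\dots,C_r$, with
\[
\varepsilon H\cdot C_i<-(K_X+\Delta)\cdot C_i\le n+1,
\]
that have the following property. For every effective $\QQ$-cycle $\alpha$ and every $\delta>0$,
\[
\alpha\approx Z+\sum_{i=1}^ra_iC_i+W,
\]
where the $a_i$ are nonnegative rational numbers, $Z$ and $W$ are effective $\QQ$-cycles, $K_X+\Delta+\varepsilon H$ is nonnegative on every component of $Z$, and $H\cdot W<\delta$.
\end{theorem}

\begin{proof}
After rescaling $H$, $\varepsilon$ and $\delta$, we may assume that $H$ is very ample. Call a curve $C$ \emph{negative} if $(K_X+\Delta+\varepsilon H)\cdot C<0$.

\medskip
\noindent\emph{Step 1.} Reduction to the strata.

\smallskip
\noindent Let $C$ be a curve and let $I$ be the set of $i$ with $D_i\cdot C<0$. Then $C$ lies on a connected component $S_C$ of $\bigcap_{i\in I}D_i$; we take $S_C=X$ if $I$ is empty. The variety $S_C$ is smooth, and by adjunction
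\begin{equation}\label{stratum}
K_{S_C}\cdot C=K_X\cdot C+\sum_{i\in I}D_i\cdot C\le(K_X+\Delta)\cdot C .
\end{equation}
Only finitely many varieties occur as $S_C$. Choose $\eta$, with $0<\eta<1$, no larger than any of the constants that Theorem~\ref{uniform} attaches to them.

\medskip
\noindent\emph{Step 2.} Rational curves.

\smallskip
\noindent A negative rational curve $R$ with $-(K_X+\Delta)\cdot R\le n+1$ has $H\cdot R<(n+1)/\varepsilon$. Such curves therefore lie in finitely many connected components of the Chow variety. Choose one of them in each of these components, and call the chosen curves $C_1,\dots,C_r$. We say that an effective $\QQ$-cycle is \emph{good} if it is effectively equivalent to a cycle $Z+\sum a_iC_i$ as in the statement. Sums and positive rational multiples of good cycles are good.

We claim that every rational curve $R$ is good, and we argue by induction on $H\cdot R$. If $R$ is not negative, it is good by definition. If $R$ is negative and $-(K_X+\Delta)\cdot R\le n+1$, then $R\approx C_i$ for some $i$. In the remaining case $-K_{S_R}\cdot R>\dim S_R+1$ by \eqref{stratum}. By Lemma~\ref{morilemma}, $R$ is then effectively equivalent to a sum of rational curves of smaller degree, and these are good.

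\medskip
\noindent\emph{Step 3.} Iteration.

\smallskip
\noindent Let $C$ be a curve. If $C$ is not negative, it is good. If it is negative, then by \eqref{stratum} Theorem~\ref{uniform} applies to $C\subset S_C$. We get $C\approx\Gamma+R$, where $R$ is good by Step 2 and $H\cdot\Gamma\le(1-\eta)H\cdot C$. Summing over components, every effective $\QQ$-cycle $W$ is effectively equivalent to the sum of a good cycle and an effective $\QQ$-cycle $W'$ with $H\cdot W'\le(1-\eta)H\cdot W$. Starting from $\alpha$ and repeating this $l$ times leaves a remainder of degree at most $(1-\eta)^lH\cdot\alpha$, which is less than $\delta$ for large $l$.
\end{proof}

\begin{cor}\label{exact}
Keep the notation of Theorem~\ref{main}, and assume that the numerical class of $\alpha$ is not a nonnegative combination of the classes of $C_1,\dots,C_r$. Then
\[
\alpha\approx Z'+\sum a_iC_i,
\]
where $a_i\ge0$ and $Z'$ is an effective $\QQ$-cycle with $(K_X+\Delta+2\varepsilon H)\cdot Z'>0$.
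\end{cor}

\begin{proof}
Fix a norm on $N_1(X)_\RR$. On effective classes it is bounded by a constant multiple of the degree. The class of $\alpha$ has positive distance from the closed cone spanned by the $C_i$. So in Theorem~\ref{main} we have $H\cdot(Z+W)\ge c$ for some $c>0$ that does not depend on $\delta$. Put $Z'=Z+W$. Then
\[
(K_X+\Delta+2\varepsilon H)\cdot Z'\ge\varepsilon c+(K_X+\Delta+\varepsilon H)\cdot W,
\]
and the last term tends to $0$ with $\delta$.
\end{proof}

\begin{cor}
Let $X$ be a Fano manifold. There are finitely many rational curves of anticanonical degree at most $n+1$ with the following property. For every curve $C\subset X$ and every $\delta>0$, some multiple of $C$ is joined in the Chow variety to a cycle in which those rational curves account for a fraction at least $1-\delta$ of the anticanonical degree.
\end{cor}

\begin{proof}
Apply Theorem~\ref{main} with $\Delta=0$, $H=-K_X$ and $\varepsilon=\frac12$. Every curve is negative, so $Z=0$.
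\end{proof}

To pass to the Chow group we need a topology on it.

\begin{definition}
Let $Y$ be a smooth projective variety with an ample divisor $H$. For $\alpha\in\CH_p(Y)_\RR=\CH_p(Y)\otimes\RR$ put
\[
\|\alpha\|=\inf\{H^p\cdot\alpha^++H^p\cdot\alpha^-\},
\]
where the infimum is taken over all effective real cycles $\alpha^\pm$ with $\alpha=[\alpha^+]-[\alpha^-]$. We say that $\alpha$ is \emph{null} if $\|\alpha\|=0$. We denote by $\Eff(Y)\subset\CH_1(Y)_\RR$ the cone generated by the curves, and by $\Psef(Y)$ its closure for this seminorm.
\end{definition}

Different ample divisors give equivalent seminorms, and the intersection number with a divisor is continuous on $\CH_1(Y)_\RR$. Part (2) of the next lemma shows that $\Psef$ is the cone described in the introduction.

\begin{lemma}\label{seminorm}
Let $Y$ be a smooth projective variety of dimension $n$, let $H$ be very ample and put $A=H^{n-1}\in\CH_1(Y)$.
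\begin{enumerate}
\item For every curve $C$, the class $(H\cdot C)A-[C]$ is effective.
\item A class $\alpha$ lies in $\Psef(Y)$ if and only if $\alpha+\delta A\in\Eff(Y)$ for all $\delta>0$.
\item Algebraically trivial $1$-cycles are null.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $g\colon Y\to\PP^n$ be a finite linear projection; it is flat. The effective cycle $g^*g_*C$ contains $C$ and has class $(H\cdot C)A$. This proves (1).

By (1), $\gamma+\delta A$ is effective whenever $\|\gamma\|<\delta$. This gives one implication in (2). The other holds because $\alpha+\delta A$ tends to $\alpha$ as $\delta\to0$.

Algebraically trivial cycles are generated by the differences $\Gamma_t-\Gamma_{t'}$ of two members of a family of effective cycles over a smooth projective curve $T$. Let $g_T$ be the genus of $T$. For every $m\geq1$, the divisor $m(t-t')+g_Tt'$ is linearly equivalent to an effective divisor of degree $g_T$. Hence $m\|\Gamma_t-\Gamma_{t'}\|\le2g_T\,H\cdot\Gamma_t$ for all $m$, which proves (3).
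\end{proof}

We can now prove the cone theorem modulo rational equivalence.

\begin{theorem}\label{chowcone}
Let $H$ be an ample divisor on $X$, let $\varepsilon>0$, and let $C_1,\dots,C_r$ be the rational curves of Theorem~\ref{main}. Then in $\CH_1(X)_\RR$ we have
\[
\Psef(X)=\Psef(X)_{K_X+\Delta+\varepsilon H\ge0}+\sum_{i=1}^r\RR_{\ge0}[C_i].
\]
The same equality holds for real $1$-cycles modulo algebraic equivalence.
\end{theorem}

\begin{proof}
The right side is contained in the left side. Let $\alpha\in\Psef(X)$, and choose effective $\QQ$-cycles $\alpha_l$ with $\|\alpha-\alpha_l\|\to0$. By Theorem~\ref{main},
\[
\alpha_l\approx Z_l+\sum_ia_{il}C_i+W_l,\qquad H\cdot W_l<1/l .
\]
By Lemma~\ref{seminorm}(3), the two sides differ by a null class. The degrees $H\cdot\alpha_l$ are bounded, hence so are the $a_{il}$. After passing to a subsequence, $a_{il}\to a_i\ge0$ for each $i$. Then $Z_l$ converges to $\beta=\alpha-\sum a_i[C_i]$. Thus $\beta\in\Psef(X)$ and
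\[
(K_X+\Delta+\varepsilon H)\cdot\beta=\lim_l\,(K_X+\Delta+\varepsilon H)\cdot Z_l\ge0 .
\]
By Lemma~\ref{seminorm}(3) again, the seminorm descends to cycles modulo algebraic equivalence, and $\Psef(X)$ is the preimage of the closed effective cone there. The last assertion follows.
\end{proof}

\begin{remark}
The list $C_1,\dots,C_r$ of Theorem~\ref{main} carries more information than the list of extremal rays. Kawamata \cite{Kawamata} gives extremal contractions of smooth fourfolds whose exceptional locus is a disjoint union of several planes. The lines in all these planes are numerically equivalent. But a family of effective cycles having one member inside one of the planes stays inside that plane, since all its members are contracted. So, for small $\varepsilon$, the list has to contain a curve in each plane.
\end{remark}

\section{Varieties dominated by products of curves}\label{products}

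The cone $\Psef(X)$ is contained in the preimage of $\NEb(X)$. In this section we prove that the two are equal when $X$ is dominated by a product of curves, that is, when there is a dominant rational map to $X$ from such a product. Abelian varieties and Fermat hypersurfaces \cite{SK} are examples. We use the action of multiplication maps on cycles, as in Beauville's decomposition \cite{Beauville}. Sebastian \cite{Sebastian} proved the smash nilpotence of numerically trivial $1$-cycles for the same class of varieties.

The following operations are bounded for the seminorms of Section~\ref{cone}: push-forward by a morphism, product with a fixed variety, and intersection with a fixed divisor class. The first two are clear. For the third, write the class as a difference of very ample classes and cut each subvariety by general members. We need one more bounded operation.

\begin{lemma}\label{blowup}
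Let $p\colon Y'\to Y$ be the blowup of a smooth projective variety along a smooth subvariety $Z$ of codimension at least $2$. Then $p^*\colon\CH_1(Y)_\RR\to\CH_1(Y')_\RR$ is bounded.
\end{lemma}

\begin{proof}
Let $H$ be very ample on $Y$ and put $n=\dim Y$. It suffices to bound $\|p^*[C]\|$ by a constant multiple of $H\cdot C$, for all curves $C$.

We have $\CH_1(Y')=p^*\CH_1(Y)\oplus\ell(\CH_0(Z))$, where $\ell$ sends a point to a line in the fiber over it \cite[6.7]{Fulton}. Let $E$ be the exceptional divisor. Suppose first that $C\not\subset Z$, and let $\widetilde C$ be its strict transform. Then $p^*[C]=[\widetilde C]+\ell(z)$ for some $z$. Intersecting with $E$ and pushing forward to $Z$ shows that $z$ is the image of $E\cdot\widetilde C$, which is effective. So $p^*[C]$ is effective. Its degree is the intersection number of $C$ with a fixed divisor, which gives the bound.

Suppose now that $C\subset Z$, and pick $x\in C$. A general linear space of codimension $n$ through $x$ meets $Y$ transversally and meets $Z$ only at $x$. Projecting from a general hyperplane of that linear space, we get a finite flat morphism $g\colon Y\to\PP^n$ that is \'etale at $x$, with $g^{-1}(g(x))\cap Z=\{x\}$. Near $x$ the cycle $g^*g_*C$ coincides with $C$. Every component of the effective cycle $C'=g^*g_*C-C$ maps onto $g(C)$, so it contains a point of $g^{-1}(g(x))$ other than $x$. Hence no component of $C'$ lies in $Z$. Moreover $[C]=(H\cdot C)H^{n-1}-[C']$ and $H\cdot C'\le(H^n)(H\cdot C)$. The bound follows from the first case.
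\end{proof}

\begin{theorem}\label{kodaira}
Let $X$ be a smooth projective variety dominated by a product of curves.
\begin{enumerate}
\item Every numerically trivial class in $\CH_1(X)_\RR$ is null.
\item $\Psef(X)$ is the preimage of $\NEb(X)$.
\item Let $H$ be very ample, let $n=\dim X$, and let $\alpha$ be a $1$-cycle whose numerical class lies in the interior of $\NEb(X)$. Then there is an $m\ge1$ such that $m\alpha-H^{n-1}$ is rationally equivalent to an effective cycle.
\end{enumerate}
\end{theorem}

\begin{proof}
For (1) it suffices to consider classes with rational coefficients.

\medskip
\noindent\emph{Step 1.} Proof of (1) for a product $Y=B_1\times\dots\times B_s$ of smooth projective curves.

\smallskip
\noindent Choose points $o_i\in B_i$. Write the diagonal of $B_i$ as the sum of the idempotent correspondences
\[
e_i^0=B_i\times\{o_i\},\qquad e_i^2=\{o_i\}\times B_i,\qquad e_i^1=\Delta_{B_i}-e_i^0-e_i^2 .
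\]
Taking products decomposes a numerically trivial class $\alpha\in\CH_1(Y)_\QQ$ into terms of the form
\[
\beta\times\prod_{i\in I_0}\{o_i\}\times\prod_{i\in I_2}B_i .
\]
Here $\{1,\dots,s\}=I\sqcup I_0\sqcup I_2$, and $\beta$ is a numerically trivial class of dimension $1-|I_2|$ on $B_I=\prod_{i\in I}B_i$ that is fixed by the correspondence $e_I=\prod_{i\in I}e_i^1$.

If $I_2\ne\emptyset$, then $\beta$ is zero or is a $0$-cycle of degree $0$. If $I_2=\emptyset$ and $|I|\le2$, then $\beta$ is zero or is a numerically trivial divisor on a surface. In these cases a multiple of the term is algebraically trivial, so the term is null by Lemma~\ref{seminorm}(3).

It remains to treat the case $I_2=\emptyset$, $|I|\ge3$. Let $j_i\colon B_i\to J_i$ be the Abel--Jacobi map based at $o_i$. Let $\mathscr P_i$ be the Poincar\'e bundle on $J_i\times B_i$, normalized to be trivial on $J_i\times\{o_i\}$. Put $J_I=\prod_{i\in I}J_i$ and $j=\prod_{i\in I}j_i$, and define
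\[
\Psi\colon\CH_1(J_I)_\RR\to\CH_1(B_I)_\RR,\qquad
\Psi(\gamma)=\mathrm{pr}_{2*}\Bigl((\gamma\times B_I)\cdot\prod_{i\in I}c_1(\mathscr P_i)\Bigr).
\]
The maps $\Psi$ and $j_*$ are bounded. By the seesaw principle, the pullback of $\mathscr P_i$ under $([m]\circ j_i)\times\mathrm{id}$ has class $m\,e_i^1$. The projection formula therefore gives
\[
\Psi\bigl([m]_*j_*\beta\bigr)=m^{|I|}e_{I*}\beta=m^{|I|}\beta .
\]
If we define the seminorm on $J_I$ by a symmetric ample divisor, then $[m]_*$ multiplies the degree of every curve by $m^2$. Hence $m^{|I|}\|\beta\|\le c\,m^2\|\beta\|$, with $c$ independent of $m$. Since $|I|\ge3$, this forces $\|\beta\|=0$.

\medskip
\noindent\emph{Step 2.} Proof of (1) in general.

\smallskip
\noindent Property (1) passes from a variety $Y$ to its blowup along a smooth subvariety $Z$. Indeed, a numerically trivial class on the blowup has the form $p^*\alpha+\ell(z)$, where $\alpha$ is numerically trivial and $z$ has degree $0$. The first summand is null by Lemma~\ref{blowup}, and the second by Lemma~\ref{seminorm}(3).

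By resolution of indeterminacies, there is then a surjective morphism $q\colon Y'\to X$ from a smooth projective variety that satisfies (1). Let $H'$ be ample on $Y'$ and let $e=\dim Y'-\dim X$. If $\alpha$ is numerically trivial on $X$, then $q^*\alpha\cdot H'^{\,e}$ is numerically trivial, hence null. Its push-forward is a positive multiple of $\alpha$, so $\alpha$ is null.

\medskip
\noindent\emph{Step 3.} Proof of (2) and (3).

\smallskip
\noindent Every class in $\NEb(X)$ is a limit of numerical classes of effective cycles. Since $N_1(X)_\RR$ has finite dimension, (1) shows that the seminorm is pulled back from a norm on $N_1(X)_\RR$. This proves (2).

Put $A=H^{n-1}$ and let $\alpha$ be as in (3). For small rational $\delta>0$, the numerical class of $\alpha-2\delta A$ lies in $\NEb(X)$. By (2) and Lemma~\ref{seminorm}(2), $\alpha-\delta A$ is a nonnegative real combination of the classes of finitely many curves. The coefficients solve a system of linear equations defined over $\QQ$, so they may be taken rational. Multiplying by a sufficiently divisible integer clears denominators and torsion, and (3) follows.
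\end{proof}

Hartshorne \cite[III.4.4]{Hartshorne} conjectured that a smooth subvariety with ample normal bundle has a multiple that moves in a large family. Fulton and Lazarsfeld \cite{FL} disproved this for surfaces. For a smooth curve with ample normal bundle, Ottem \cite{Ottem} proved that the numerical class lies in the interior of $\NEb(X)$. Theorem~\ref{kodaira} lifts his result to the Chow group.

\begin{cor}\label{amplenormal}
Let $X$ be a smooth projective variety dominated by a product of curves, and let $C\subset X$ be a smooth curve with ample normal bundle. Then there is an $m\ge1$ such that every point of $X$ lies on an effective cycle rationally equivalent to $mC$.
\end{cor}

\begin{proof}
By Ottem's theorem and Theorem~\ref{kodaira}(3), $mC$ is rationally equivalent to $H^{n-1}$ plus an effective cycle. Complete intersection curves pass through every point.
\end{proof}

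We close by recording what the arguments above leave undecided.

\begin{remark}
\
\begin{enumerate}
\item We do not know whether one can take $W=0$ in Theorem~\ref{main}. Corollary~\ref{exact} removes the remainder only outside a polyhedral cone.
\item We do not know whether $\Psef(X)$ is the preimage of $\NEb(X)$ for every smooth projective variety. The proof of Theorem~\ref{chowcone} does not depend on the answer, and a positive answer would not by itself give Theorem~\ref{main}.
\item Corollary~\ref{amplenormal} concerns rational equivalence. It does not assert that the cycle $mC$ itself deforms in the Chow variety.
\end{enumerate}
\end{remark}

\end{document}
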